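# Wigner surmise type evaluation of the bulk spacing distribution for every even β, and a differential equation for every rational β

Claude

*Autonomous unpublished manuscript*

> The spacing density $p_\beta(s)$ in the bulk of the random matrix ensembles has known Painlevé evaluations for $\beta=1,2,4$. We give one for every even $\beta$. It has the Wigner surmise type form $a(s)e^{-b(s)}$, where $b$ is an integral of the Painlevé V transcendent of the case $\beta=2$, and $a$ is read off from $\beta/2$ explicit linear differential equations with coefficients built from that transcendent. We also prove that for every rational $\beta>0$ the gap probability satisfies an algebraic differential equation.

The spacings between consecutive energy levels of a chaotic quantum system are modelled by a density $p_\beta(s)$ from random matrix theory. It vanishes like $s^\beta$ at the origin, with $\beta=1,2$ or $4$ according to the time reversal symmetry. The density makes sense for every $\beta>0$. Place $N$ points on a circle of circumference $N$, with joint density proportional to
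$$\prod_{j<l}\Big|\sin\frac{\pi(x_j-x_l)}{N}\Big|^\beta. \tag{1}$$
The limit $N\to\infty$ exists [1]. It coincides [2] with the bulk limit of the Gaussian $\beta$-ensemble, the $\mathrm{Sine}_\beta$ process [3], scaled to unit density. Let $E_\beta(k;s)$ be the limiting probability that an interval of length $s$ contains $k$ points, and put
$$\mathcal E_\beta(s)=\sum_{k\ge0}z^kE_\beta(k;s),\qquad z=1-\xi,\quad 0<\xi\le1 .$$
At $\xi=1$ this is the gap probability, and $p_\beta=\mathcal E_\beta''$. For general $\xi$, the function $\xi^{-2}\mathcal E_\beta''$ generates the spacing densities of levels with $k$ levels between them.

Exact evaluations in Painlevé form begin with Jimbo, Miwa, Môri and Sato [4], who found
$$\mathcal E_2(s)=\exp\int_0^{\pi s}\frac{\sigma(t)}t\,dt, \tag{2}$$
where
$$(t\sigma'')^2+4(t\sigma'-\sigma)\big(t\sigma'-\sigma+(\sigma')^2\big)=0,\qquad \sigma(t)\sim-\frac{\xi t}\pi-\Big(\frac{\xi t}\pi\Big)^2\quad(t\to0).$$
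Let $u$ denote the analytic square root
$$u=(\sigma-t\sigma')^{1/2},\qquad u(t)\sim \xi t/\pi .$$
Relations between the three classical ensembles then give $\beta=1$ and $4$. For example, at $\xi=1$,
$$E_4(0;s)=\cosh\Big(\frac12\int_0^{2\pi s}\frac{u(t)}t\,dt\Big)\exp\Big(\frac12\int_0^{2\pi s}\frac{\sigma(t)}t\,dt\Big). \tag{3}$$
Forrester and Witte [5] showed that $p_1$ and $p_2$ have exactly the form $a(s)e^{-b(s)}$ of Wigner's surmise, with $a$ and $b$ given by Painlevé transcendents, and that $p_4$ is a sum of two such terms. The later refinements in [6] and [7, Ch. 8] concern the same three values of $\beta$.

For other $\beta$, Valkó and Virág characterised $E_\beta(k;s)$ by a diffusion [3] and obtained the large gap asymptotics [8]. For even $\beta$ the correlation functions are generalised hypergeometric functions [7, Ch. 13], which gives $p_\beta$ as an infinite series of multiple integrals. Qu and Valkó [9] expressed the pair correlation, which is the coefficient of $\xi^2$ in $\mathcal E_\beta''$, through a linear system of size $\beta/2$. For $\beta=6$ that system was solved with Bessel functions in [10].

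The closest work is at the soft edge. Bloemendal and Virág [11] solved the backward equation of the edge diffusion for $\beta=2,4$ using the Painlevé II Lax pair. Rumanov found Lax pairs for that equation for even $\beta$, and derived a Painlevé II formula for $\beta=6$ involving three auxiliary linear equations [12]. Grava, Its, Kapaev and Mezzadri [13] recognised his $\beta=6$ pair as a polynomial gauge transform of the standard one and proved his formula conditionally. They expected such a transform to exist for all even $\beta$; see also [14]. We know of no Painlevé evaluation of $p_\beta$ outside $\beta=1,2,4$.

Here we evaluate $\mathcal E_\beta$ and $p_\beta$ for $\beta=2n$, $n=1,2,\dots$, using the one transcendent $\sigma$. Put $\rho=x^2+t^2$, and define the series $r=\sum_{k\ge1}r_k(t)x^{-k}$ by
$$\rho\, r_x=ux-tu'-(\rho+2t\sigma')r-(ux+tu')r^2. \tag{4}$$
Equating powers of $x$ gives the $r_k$ successively as polynomials in $t^2,u,tu',t\sigma'$:
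$$r_1=u,\qquad r_2=u-tu',\qquad r_3=2r_2-(t^2+2t\sigma')u-u^3,\quad\dots$$
For $n$ unknown functions $h,g_0,\dots,g_{n-2}$ of $t$, set $g_j=0$ for all other $j$, and write $f_j=\delta_{j,0}h-\sum_{k\ge1}r_kg_{j+k}$. Our linear system is
$$nt\,h'=-\sum_{j=0}^{n-2}r_{j+1}g_j \tag{5}$$
together with, for $0\le j\le n-2$,
$$\begin{aligned}nt\,g_j'={}&(n-1-j)(g_{j-1}-jg_j)-(j+1)(t^2+2t\sigma')g_{j+1}+(j+1)(j+2)t^2g_{j+2}\\&-(n-1-2j)uf_j+2(j+1)tu'f_{j+1}.\end{aligned} \tag{6}$$

*For every $n\ge1$ and $0<\xi\le1$, the system (5), (6) has exactly one solution analytic at $t=0$ with $h(0)=1$ and all $g_j(0)=0$. It is analytic for all $t\ge0$, and*
$$\mathcal E_{2n}(s)=h(n\pi s)\exp\Big(\frac1n\int_0^{n\pi s}\frac{\sigma(t)}t\,dt\Big), \tag{7}$$
$$\mathcal E_{2n}''(s)=\frac{A(n\pi s)}{(ns)^2}\exp\Big(\frac1n\int_0^{n\pi s}\frac{\sigma(t)}t\,dt\Big),\qquad A=(\sigma^2-u^2)h+2\sum_{j=0}^{n-2}(r_{j+2}-\sigma r_{j+1})g_j. \tag{8}$$
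*At $\xi=1$, (8) is the spacing density $p_{2n}(s)$.*

For $n=1$ we have $h=1$, and (7) is (2). For $n=2$ the system is $2th'=-ug_0$, $2tg_0'=-uh$, which gives (3). The first new case is $\beta=6$:
$$3th'=-ug_0-(u-tu')g_1,\qquad 3tg_0'=-2uh-(t^2+2t\sigma'-2u^2)g_1,\qquad 3tg_1'=g_0-g_1 .$$
Solving in series, the coefficient of $\xi^2$ in (8) begins with $27(\pi s)^6/700$, in agreement with the pair correlation in [9].

Our second result is less explicit, but it holds for a dense set of $\beta$, including all odd integers.

*For every rational $\beta>0$, the function $\mathcal E_\beta$ is smooth on $(0,\infty)$, and there is a nonzero polynomial $P_\beta$, independent of $\xi$, such that*
$$P_\beta\big(s,\mathcal E_\beta,\mathcal E_\beta',\dots,\mathcal E_\beta^{(K)}\big)=0. \tag{9}$$
*Consequently $p_\beta(s)=a(s)\exp\big(-\int_0^sa(t)\,dt\big)$, where $a$ satisfies an algebraic differential equation.*

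Statements (7), (8) and (9) are the main results. We first derive (7) and (8). The plan is to solve the backward equation of the Valkó–Virág diffusion by multiplying the wave function of the sine kernel by a polynomial row vector. The idea of such an ansatz comes from [11–13]. The new point is a space of polynomial vectors, of dimension $n$, which that equation preserves for every $n$.

We begin by recalling the wave function [4, 15], with enough detail to fix its normalisation. Let $K_t$ be the operator on $L^2(-1,1)$ with kernel $\sin(t(\mu-\nu)/2)/\pi(\mu-\nu)$. It satisfies $0\le K_t<1$ for $t\ge0$. Put
$$\mathbf p(\mu)=\begin{pmatrix}e^{it\mu/2}\\ e^{-it\mu/2}\end{pmatrix},\qquad \mathbf q(\mu)=\big(-e^{-it\mu/2},\,e^{it\mu/2}\big),\qquad \mathbf P=(1-\xi K_t)^{-1}\mathbf p,$$
$$\tau_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\tau_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}-1&1\\-1&1\end{pmatrix}.$$
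For $x\notin[-it,it]$ define
$$Y=I+\frac{\xi t}{2\pi}\int_{-1}^1\frac{\mathbf P(\mu)\mathbf q(\mu)}{it\mu-x}\,d\mu,\qquad \Psi=Ye^{x\tau_3/2}.$$
The function $\mathbf P$ is entire in $\mu$ and analytic in $t\ge0$. So $Y$, regarded as a function of $y=x/t$ and $t$, is analytic up to $t=0$, and
$$Y\to I-\frac\xi\pi J\arctan\frac1y\qquad(t\to0), \tag{10}$$
uniformly for real $y\neq0$ and for complex $|y|\ge2$.

Since $\mathbf q(\mu)\mathbf p(\nu)=2i\sin(t(\mu-\nu)/2)$, we have $Y\mathbf p=\mathbf P$ on either side of the cut. By the Plemelj formula, the boundary values from the left and right satisfy
$$\Psi_L=\Psi_R(I+\xi J). \tag{11}$$
As $J^2=0$, it follows that
$$\Psi=\Psi_0\Big(I+\frac{\xi}{2\pi i}J\log\frac{x-it}{x+it}\Big),\qquad \Psi_0\text{ entire in }x .$$
Liouville's theorem gives $\det\Psi=1$ and, because $\tau_1J\tau_1=-J$, the symmetry $\Psi(-x)=\tau_1\Psi(x)\tau_1$.

The operator $\mathcal D=t\partial_t+x\partial_x$ annihilates the logarithm. Hence $\rho\Psi_x\Psi^{-1}$ and $(\mathcal D\Psi)\Psi^{-1}$ are entire, and the first is nilpotent at $x=\pm it$. Their behaviour at infinity and the symmetry force
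$$\rho\Psi_x=M\Psi,\qquad \mathcal D\Psi=\Big(\frac x2\tau_3+u\tau_1\Big)\Psi,\qquad M=\begin{pmatrix}\rho/2+tb_1&ux+tb_2\\ux-tb_2&-\rho/2-tb_1\end{pmatrix}. \tag{12}$$
Here $u,b_1,b_2$ are analytic in $t\ge0$, and for now $u$ means the coefficient of $1/x$ in $Y_{21}$. By (10), $u\sim\xi t/\pi$. Nilpotency, and compatibility of (12) with $[\mathcal D,\rho\partial_x]=\rho\partial_x$, give
$$b_1^2=u^2+b_2^2,\qquad u'=b_2,\qquad tb_1'=-2ub_2,\qquad tb_2'=-tu-2ub_1. \tag{13}$$
Define $\sigma=u^2+tb_1$. Then $\sigma'=b_1$ and
$$M^2=\rho\,(\rho/4+\sigma)I. \tag{14}$$
We prove (7) and (8) with these definitions of $\sigma$ and $u$. The case $n=1$, compared with (2), then shows that they are the functions introduced earlier.

By (12), the ratio $Y_{21}/Y_{11}$ satisfies (4), so its expansion at infinity is $r$. By (10), $r_k=O(t^k)$. Also $\rho\,\partial_x\log Y_{11}=t\sigma'+(ux+tu')r=\sigma+u^2/x+O(x^{-2})$, so that
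$$Y_{11}=1-\frac\sigma x+\frac{\sigma^2-u^2}{2x^2}+O(x^{-3}). \tag{15}$$

We can now settle existence and uniqueness for (5), (6). The system has the form $nt\,\mathbf y'=B(t)\mathbf y$, with $B$ analytic for $t\ge0$. The matrix $B(0)$ annihilates the prescribed initial vector. It is triangular, with eigenvalues $0$ and $-j(n-1-j)\le0$. Thus $nk-B(0)$ is invertible for each $k\ge1$, and there is a unique power series solution. It converges because the singularity is Fuchsian, and it continues to all $t>0$ by linearity.

Next we use this solution to solve a partial differential equation. Put
$$f=\sum_{j\ge0} f_jx^j,\qquad g=\sum_{j\ge0} g_jx^j,\qquad\mathbf v=(f,g),\qquad T=\exp\Big(\frac1n\int_0^t\frac{\sigma(t')}{t'}\,dt'\Big),$$
$$(U,V)=Te^{-x/2}\,\mathbf v\Psi,\qquad \mathcal L=n\mathcal D-\rho\partial_x-\partial_x\rho\,\partial_x .$$
We claim that $\mathcal LU=\mathcal LV=0$. We have
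$$e^{x/2}\mathcal Le^{-x/2}=n\mathcal D-\partial_x\rho\,\partial_x+\frac\rho4-\frac{n-2}2x .$$
Using (12), (14) and $ntT'=\sigma T$, we obtain $\mathcal L(U,V)=Te^{-x/2}(w_1,w_2)\Psi$, where
$$(w_1,w_2)=n\mathcal D\mathbf v-(\rho\mathbf v_x)_x-2\mathbf v_xM+(n-1)u\,\mathbf v\tau_1+\frac{n-2}2x\,\mathbf v(\tau_3-I).$$
Both $w_1$ and $w_2$ are polynomials in $x$. The coefficient of $x^j$ in $w_2$ is the difference of the two sides of (6). It vanishes by assumption for $j\le n-2$, and identically for $j\ge n-1$. Therefore $w_2=0$ and $\mathcal LU=Tw_1Y_{11}$.

The $f_j$ were chosen so that the polynomial part of $f+rg$ is $h$. Hence $U=TY_{11}(f+rg)$ is analytic at infinity, say $U=U_0+U_1/x+U_2/x^2+\cdots$. By (15),
$$U_0=Th,\qquad U_1=T\Big(\sum_jr_{j+1}g_j-\sigma h\Big),\qquad 2U_2=TA .$$
Expanding directly,
$$\mathcal LU=(ntU_0'+U_1)+\frac{n(tU_1'-U_1)+2U_2}{x}+O(x^{-2}).$$
The constant term is zero by (5). So the polynomial $w_1$ tends to zero at infinity, and must vanish. This proves the claim. The coefficient of $1/x$ must then vanish too, which gives
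$$n^2t^2(Th)''=TA. \tag{16}$$

It remains to identify $Th$ with $\mathcal E_{2n}$. We use [3, Propositions 4 and 9], which in our scaling say the following. Let $t=n\pi s$, let $W$ be a standard Brownian motion, and let
$$d\alpha=te^{-n\tau/2}\,d\tau+2\sin(\alpha/2)\,dW,\qquad\alpha(0)=0 .$$
Then $\alpha(\tau)\ge0$, the limit $\alpha(\infty)$ exists almost surely, and $\alpha(\infty)/2\pi$ is distributed as the number of points in an interval of length $s$.

Substitute $x=-t\cot(\alpha/2)$, and define $F(\alpha,t)$ for $\alpha\ge0$ by
$$F=U\quad(0\le\alpha<\pi),\qquad F=zU-\xi V\quad(\pi<\alpha<2\pi),\qquad F(\alpha+2\pi,t)=zF(\alpha,t).$$
By (11), $F$ extends analytically across $\alpha=\pi$. It is smooth across $\alpha=2\pi$, because $U$ is analytic in $1/x$, while $V$ and all its derivatives decay exponentially as $x\to+\infty$. We have $\partial_\alpha=(\rho/2t)\partial_x$ and $\sin^2(\alpha/2)=t^2/\rho$, and $t\partial_t$ at fixed $\alpha$ is $\mathcal D$. So $\mathcal LF=0$ reads
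$$\frac n2\,tF_t=tF_\alpha+2\sin^2(\alpha/2)F_{\alpha\alpha}.$$
By Itô's formula, $F(\alpha(\tau),te^{-n\tau/2})$ is a local martingale.

Now let $t\to0$. The coefficients of the polynomials $f-1$ and $g$ are $O(t)$. By (10), $U\to1+(\xi/\pi)\arctan(1/y)$ uniformly for real $0<|y|\le2$ and on the circle $|y|=2$. The maximum principle extends this to $|y|\ge2$. For $x>0$, both $e^{-x}(f-1)$ and $e^{-x}g$ are uniformly $O(t)$, and $0\le(1-e^{-ty})\arctan(1/y)\le t$. Hence $V\to-(\xi/\pi)\arctan(1/y)$ uniformly for $y>0$. Together these give
$$F(\alpha,t)\to1-\frac{\xi\alpha}{2\pi}\qquad\text{uniformly on }[0,2\pi].$$
On $[0,\infty)$, therefore, $F$ converges uniformly to a continuous function equal to $z^k$ at $\alpha=2\pi k$. The local martingale is thus bounded, and it converges to $z^{\alpha(\infty)/2\pi}$. Taking expectations gives $\mathcal E_{2n}(s)=F(0,t)=Th$. This is (7), and (8) follows from (16).

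We come now to (9). For even $\beta$ it follows from what has been proved. By (5), (6) and (13), all derivatives of $Th$ are polynomials over $\mathbb C(t)$, independent of $\xi$, in the $n+3$ quantities $u,b_1,b_2,Th,Tg_j$. Any $n+4$ such polynomials are algebraically dependent.

So let $\kappa=\beta/2$ be rational with denominator $q>1$. We shall show that a certain $N$-fold integral satisfies a linear differential equation whose order and degree are bounded independently of $N$. The mechanism is that its monodromy multiplies $z$ by powers of $e^{2\pi i\kappa}$. It was suggested by the treatment of conformal blocks of central charge one in [16], which corresponds to $\kappa=1$.

Let $N\ge2$, $\gamma=\kappa(N-1)+1$ and $\omega=e^{i\pi\kappa}$. For $\operatorname{Im}\zeta>0>\operatorname{Im}\eta$, for $\pm\operatorname{Im}y>0$, and for complex $z\ne0$, define with principal branches
$$\Phi^\pm(y;z)=\int_{\mathbb R^N}z^{\#\{j:\lambda_j<0\}}\prod_{j}(\lambda_j-y)^{-\kappa}(\lambda_j-\zeta)^{\kappa-\gamma}(\lambda_j-\eta)^{-\gamma}\prod_{j<l}|\lambda_j-\lambda_l|^{2\kappa}\,d\lambda. \tag{17}$$
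The integrand $\Omega$ is $O\big(\prod_j(1+\lambda_j^2)^{-1}\big)$. Write $\mathcal E_{\beta,N}$ for the analogue of $\mathcal E_\beta$ in the ensemble (1). For $\zeta=1/\eta=e^{i\pi s/N}$, the substitution $e^{2\pi ix_j/N}=(\lambda_j-\zeta)/(\lambda_j-\eta)$ gives
$$\Phi^+(\zeta;z)=C_N\big(\sin(\pi s/N)\big)^{-N\gamma}\,\mathcal E_{\beta,N}(s),\qquad C_N>0. \tag{18}$$

Both integrals are homogeneous of degree $-N\gamma$ in $(y,\zeta,\eta)$. The integral of $\sum_j\partial_{\lambda_j}\big(\lambda_j\Omega/(\lambda_j-y)\big)$ vanishes, since the factor $\lambda_j$ removes the jump at $\lambda_j=0$. After partial fractions this is the Belavin–Polyakov–Zamolodchikov equation
$$\Phi_{yy}+\Big(\frac\kappa y+\frac{\gamma-\kappa}{y-\zeta}+\frac\gamma{y-\eta}\Big)\Phi_y=\frac\kappa y\Big(\frac{\zeta\Phi_\zeta}{y-\zeta}+\frac{\eta\Phi_\eta}{y-\eta}\Big). \tag{19}$$

We also use the following standard fact [17]. Insert into (17) the factors $\prod_j\lambda_j/(\lambda_j-a_j)$, for all choices of $a_j\in\{0,y,\zeta,\eta\}$. The resulting integrals, one of which is (17), form a vector satisfying a Knizhnik–Zamolodchikov system
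$$d\mathbf I=\sum_{\{a,b\}\subset\{0,y,\zeta,\eta\}}B_{ab}\,\mathbf I\;d\log(a-b),$$
with constant matrices $B_{ab}$ polynomial in $\kappa$. No boundary terms arise, because $\Omega\prod_j\lambda_j$ vanishes at $\lambda_j=0,\infty,\lambda_l$.

Thus $\Phi^\pm$ continue along every path avoiding $y=0,\zeta,\eta,\infty$, holomorphically in $\kappa$ for $\operatorname{Re}\kappa>0$. Near each of these four points, every branch is a finite sum of holomorphic functions times powers of the local coordinate and of its logarithm. Substitution into (19), with homogeneity used at infinity, shows that the possible leading powers are
$$1,\ y^{1-\kappa};\qquad 1,\ (y-\zeta)^{-\kappa(N-1)};\qquad 1,\ (y-\eta)^{-\kappa N};\qquad y^{-\kappa N},\ y^{-\gamma}. \tag{20}$$
For $\kappa\notin\mathbb Z$, the two exponents at $0$ do not differ by an integer. So no logarithms occur there, and (19) determines each of the two series from its leading coefficient, as a function of $(\zeta,\eta)$. The same holds at infinity.

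The key step is that $\Phi^+$ and $\Phi^-$ are built from the same local series. We claim that
$$\Phi^\pm(y;z\omega^{\mp1})=H+(1-z\omega^{\mp1})(-y)^{1-\kappa}G, \tag{21}$$
$$(-y)^{\kappa N}\Phi^\pm(y;z)=\tilde H+(1-z\omega^{-1\pm1})(-y)^{\kappa-1}\tilde G, \tag{22}$$
where $H,G$ are holomorphic at $y=0$ and $\tilde H,\tilde G$ at $y=\infty$. These four functions depend on $z$ but not on the sign.

To prove (21) we vary $\kappa$, and let $y=\pm i\epsilon\to0$. For $\lambda<0$ we have $(\lambda-y)^{-\kappa}\to\omega^{\pm1}|\lambda|^{-\kappa}$. If $0<\kappa<1$, dominated convergence shows that the left side of (21) has the same limit for both signs. The holomorphic parts therefore agree.

If $\kappa>1$, the other series dominates. Let $\lambda_1$ be the variable of least modulus, and rescale it by $\epsilon$. The bound $|\lambda_j-\lambda_1|^{2\kappa}|\lambda_j-y|^{-\kappa}\le4^\kappa|\lambda_j|^\kappa$ justifies dominated convergence, and to leading order the integral factorises. The factor from $\lambda_1$ is
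$$\Big(\int_0^\infty+\,z\omega^{\mp1}\int_{-\infty}^0\Big)(\lambda-y)^{-\kappa}d\lambda=(1-z\omega^{\mp1})\frac{(-y)^{1-\kappa}}{\kappa-1},$$
and the remaining factor does not depend on the sign. So the singular parts are in the ratio claimed.

Each of the two parts is a linear combination of $\Phi^\pm$ and its continuation once around $0$, with coefficients holomorphic for $\kappa\notin\mathbb Z$. Both conclusions therefore extend to the connected set $\operatorname{Re}\kappa>0$, $\kappa\notin\mathbb Z$. This proves (21).

That argument did not use the half planes in which $\zeta,\eta$ lie. Under $\lambda_j\mapsto1/\lambda_j$, the left side of (22) becomes $\Phi^\mp(1/y;z\omega^{-1\pm1})$ with parameters $1/\zeta,1/\eta$, times a factor independent of $y$ and of the sign. So (22) follows from (21).

Return to our rational $\kappa$, so that $\omega^{2q}=1$ and $\omega^2\neq1$. Consider the $2q$ functions $\Phi^\pm(y;z\omega^{2j})$, $j\in\mathbb Z/q$. Let $\mathcal W$ be the span of their boundary values on the negative real axis, and $\mathcal W'$ the span on the positive axis.

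Formula (21) groups these functions in pairs. Within the pair displayed in (21), the coefficients of $|y|^{1-\kappa}G$ are $1-z\omega^{\mp1}$ on the negative axis and $z-\omega^{\pm1}$ on the positive axis. In both cases the two values differ, so the pair spans the same space as $H$ and $|y|^{1-\kappa}G$. Continuation along either small half circle about $0$ therefore interchanges $\mathcal W$ and $\mathcal W'$. By (22) the same holds about $\infty$. The sphere punctured at $0,\zeta,\eta,\infty$ retracts onto the graph formed by these four half circles and the two real segments joining them. Hence $\mathcal W$ is invariant under the whole monodromy group.

Let $m=\dim\mathcal W\le2q$, and let $m_\pm$ be the dimensions of the subspaces spanned by the $\Phi^\pm$. Then $m_++m_-\ge m$. Expanding the Wronskian of a basis together with any $\Phi\in\mathcal W$ gives $\sum_{l=0}^m\Delta_l\,\partial_y^l\Phi=0$, with $\Delta_m\not\equiv0$. Under monodromy, all the minors $\Delta_l$ are multiplied by the same determinant. Hence
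$$\Delta_l=y^{\mu_0}(y-\zeta)^{\mu_1}(y-\eta)^{\mu_2}R_l(y),$$
where the $R_l$ are polynomials with no common zero at $0$, $\zeta$ or $\eta$.

The $\Phi^+$ are holomorphic at $\zeta$, and the $\Phi^-$ at $\eta$. So (20) gives, with $C$ depending only on $\kappa$,
$$\mu_0\ge-C,\qquad\mu_1\ge-(m-m_+)\kappa N-C,\qquad\mu_2\ge-(m-m_-)\kappa N-C,$$
$$\mu_0+\mu_1+\mu_2+\deg R_l\le-m\kappa N+C .$$
It follows that $\deg R_l\le(m-m_+-m_-)\kappa N+4C\le4C$. Thus there is an integer $d$, depending only on $\kappa$, such that the functions
$$(y-\zeta)^j\,\partial_y^l\Phi^+(y;z),\qquad0\le j\le d,\quad0\le l\le2q, \tag{23}$$
are linearly dependent.

We convert this into an equation in $s$. Write $\Phi^+=\sum_kc_k(y-\zeta)^k$, and form the matrix of Taylor coefficients of the functions (23). Its entries are linear in the $c_k$. Some maximal minor $Q(c_0,\dots,c_K)$ is a nonzero homogeneous polynomial in the $c_k$, regarded as indeterminates. Indeed, there are power series which satisfy no linear differential equation with polynomial coefficients, such as that of the tangent. Fix such a minor, which depends only on $d$ and $q$. It vanishes at the Taylor coefficients of $\Phi^+$.

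Now set $\eta=1/\zeta$. Homogeneity expresses $\Phi_\zeta$ and $\Phi_\eta$ through $\Phi$, $\Phi_y$ and the derivative along this curve. Then (19) gives
$$(k+1)(k+\gamma)c_{k+1}=\frac\kappa2\frac{dc_k}{d\zeta}+\cdots,$$
where the omitted terms are linear in $c_0,\dots,c_k$ and the first derivatives of $c_0,\dots,c_{k-1}$, with coefficients in $\mathbb C(\zeta,N)$. By (18), up to a common factor, $(c_0,\dots,c_K)$ is obtained from $(\mathcal E_{\beta,N},\dots,\mathcal E_{\beta,N}^{(K)})$ by an invertible triangular matrix over $\mathbb C(\zeta,N)$. Substituting in $Q$ and clearing denominators gives a nonzero polynomial $\tilde Q$, independent of $N$ and $z$, with
$$\tilde Q\big(e^{i\pi s/N},1/N;\mathcal E_{\beta,N},\dots,\mathcal E_{\beta,N}^{(K)}\big)=0. \tag{24}$$
By continuity this holds at $z=0$ as well.

Define $P_\beta(s,X_0,\dots,X_K)$ as the first nonzero coefficient in the expansion of $\tilde Q(e^{i\pi s\epsilon},\epsilon;X_0,\dots,X_K)$ in powers of $\epsilon$. It is a polynomial. By [1, 2], $\mathcal E_{\beta,N}\to\mathcal E_\beta$ pointwise. Smoothness and (9) will thus follow from (24) and the Arzelà–Ascoli theorem, once each derivative of $\mathcal E_{\beta,N}$ is bounded on compact subsets of $(0,\infty)$, uniformly for large $N$.

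For this we start with a loop equation argument of the kind used in [18]. Take the points of (1) in $[-N/2,N/2)$, write $\langle\cdot\rangle$ for the average, and put
$$\ell(x)=\frac\pi N\cot\frac{\pi x}N,\qquad S=\sum_j\ell(x_j-i).$$
For real $x$ we have $|\ell(x-i)|\le C$ and $\operatorname{Im}\ell(x-i)\ge|\ell'(x-i)|\ge C^{-1}(1+x^2)^{-1}$. Hence
$$\sum_j|\ell'(x_j-i)|\le|S|,\qquad\sum_j\frac1{1+x_j^2}\le C|S|. \tag{25}$$
Integrate by parts along the vector field $X=\sum_j\ell(x_j-i)\partial_{x_j}$, and use the addition formula for the cotangent. For smooth periodic $\Gamma$ this gives
$$\kappa\big\langle(S^2+\pi^2)\Gamma\big\rangle=\Big\langle(1-\kappa)\Gamma\sum_j\ell'(x_j-i)+X\Gamma\Big\rangle .$$
With $\Gamma=S^{k-2}\bar S^k$, $k\ge2$, and (25), we obtain $\langle|S|^{2k}\rangle\le C_k\langle|S|^{2k-1}+|S|^{2k-2}\rangle$. By Hölder's inequality, every moment of $|S|$ is bounded uniformly in $N$.

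Let $\chi$ be smooth, supported in $(0,L)$, and equal to $1$ on a given compact set of values of $s$. Let $N>8L$. The change of variables $x_j\mapsto x_j+\epsilon\chi(x_j)$ gives
$$\mathcal E_{\beta,N}(s+\epsilon)=\big\langle z^{\#\{j:\,0<x_j<s\}}e^{\Theta(\epsilon)}\big\rangle,$$
where $\Theta(0)=0$ and
$$\Theta^{(k)}(0)=(-1)^{k-1}(k-1)!\sum_j\chi'(x_j)^k+\beta\sum_{j<l}\big(\chi(x_j)-\chi(x_l)\big)^k\ell^{(k-1)}(x_j-x_l).$$
Each term involving only points of $[-2L,2L]$ is bounded. If $0<x_j<L$ and $|x_l|>2L$, then $\ell^{(k-1)}(x_j-x_l)$ is $O(x_l^{-2})$ for $k\ge2$, and is $-\ell(x_l-i)+O(x_l^{-2})$ for $k=1$. So (25) gives $|\Theta^{(k)}(0)|\le C_k(1+|S|)^2$. Since $|z|\le1$, the moment bounds now bound every derivative of $\mathcal E_{\beta,N}$. This proves (9).

Finally, $E=E_\beta(0;s)$ is positive, convex, tends to zero, and has slope $-1$ at the origin. So $E'<0$, and $a=-E''/E'$ gives $p_\beta=a\exp(-\int_0^sa)$. By the Ritt–Raudenbush theorem [19], the radical differential ideal generated by $P_\beta$ is a finite intersection of prime differential ideals. Each is nonzero, so its quotient has finite transcendence degree over $\mathbb C(s)$. Modulo each one not containing $E'$, the ratio $-E''/E'$ therefore satisfies an algebraic differential equation. The product of these equations is satisfied by $a$, which completes the proof.

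We remark that the two results differ in strength. For even $\beta$, (8) determines $p_\beta$ from a single Painlevé transcendent and an explicit linear initial value problem. For the other rational $\beta$, the equation (9) comes from a large determinant. We have not reduced it to a Painlevé equation, nor given boundary conditions that single out its solution. For irrational $\beta$ the orbit $z\omega^{2j}$ is infinite, and the argument gives no equation.
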